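\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Sym}{Sym}

\title{Linear independence of Bernoulli and Euler numbers modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B68; Secondary 11A07, 11J72, 11M32}

\begin{document}

\begin{abstract}
In congruences modelled on series, the Bernoulli number $B_{p-s}$ modulo a prime $p$ takes the place of $\zeta(s)$. We prove that among the sequences $(B_{p-s}\bmod p)_p$ with $s\le K$ there are
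$$\gg (K/\log K)^{2/3}$$
which are linearly independent over $\Q$, even if $p$ is confined to a set of positive upper density. We also prove that, outside a set of primes of upper density $O(K^{-1/2}\log K)$, at least $\sqrt K/20$ of these residues are nonzero, and that for $1/2<\theta\le1$ the primes dividing every $B_{p-s}$ with $k\le s\le k+k^\theta$ have upper density $O(k^{1-2\theta+\varepsilon})$. All three results hold for the Euler numbers $E_{p-s}$ as well.
\end{abstract}

\maketitle

\section{Introduction}

Let $p>5$ be a prime. Z.-W. Sun \cite{S} matched the series
$$\sum_{k=1}^\infty\frac{(-1)^k}{k^3\binom{2k}k}=-\frac25\zeta(3),$$
which Ap\'ery \cite{A} used in showing that $\zeta(3)$ is irrational, with the congruence
$$\sum_{k=1}^{(p-1)/2}\frac{(-1)^k}{k^3\binom{2k}k}\equiv-2B_{p-3}\pmod p .$$
Other congruences discussed in \cite{S} have the Euler number $E_{p-3}$ on the right-hand side. In higher weight it is $B_{p-s}$ that corresponds to $\zeta(s)$. For example, if $s\ge3$ is odd and $p>s+1$, then (cf. \cite{Su} and \cite{KZ})
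\begin{equation}\label{double}
\sum_{k=1}^{p-1}\frac1{k^{s-1}}\equiv\frac{s-1}s\,pB_{p-s}\pmod{p^2}
\quad\text{and}\quad
\sum_{0<j<k<p}\frac1{jk^{s-1}}\equiv B_{p-s}\pmod p .
\end{equation}

One would like to know that the constants in such congruences are nontrivial and independent of one another, as the odd zeta values are believed to be. To make this precise, for an infinite set $S$ of primes put
$$\A_S=\prod_{p\in S}\F_p\Big/\bigoplus_{p\in S}\F_p .$$
This is a $\Q$-algebra. When $S$ consists of all primes it is the ring $\A$ of Kaneko and Zagier \cite{KZ}. For $s\ge2$ we consider its elements
$$\mathbf b_s=(B_{p-s}\bmod p)_p\quad\text{and}\quad \mathbf e_s=(E_{p-s}\bmod p)_p,$$
which vanish when $s$ is even. The element $\mathbf b_s/s$ is the finite zeta value $Z_\A(s)$. The upper density of $S$ will always mean $\limsup_{x\to\infty}|S\cap[1,x]|/\pi(x)$.

For real zeta values, Ball and Rivoal \cite{BR} proved that $1,\zeta(3),\zeta(5),\ldots,\zeta(K)$ span a space of dimension $\gg\log K$ over $\Q$, and Fischler \cite{F2} raised this to $0.21\sqrt{K/\log K}$ for large odd $K$. Fischler, Lai, Sprang and Zudilin \cite{FLSZ} found $\gg\sqrt{K\log\log K/\log K}$ irrational numbers among these values. In $\A$ even non-vanishing is a recent result. In 2026 Matsusaka \cite{M} proved by a determinant method that $\mathbf b_3$ and $\mathbf b_5$ are not both zero. Bachmann \cite{B} then obtained $\mathbf b_3\ne0$, and Ogarko \cite{O} showed that $p\nmid B_{p-3}$ for more than a quarter of the primes. These three papers do not decide whether $\mathbf b_s\neq0$ for infinitely many $s$.

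Our main result is a theorem of Ball--Rivoal type with exponent $2/3$.

\begin{theorem}\label{T1}
Let $S$ be a set of primes of upper density $\delta>0$. Let $2\le k<K$ be integers, put $L=5+\log K$, and suppose that $\delta(K-k)^3>128K^2L$. Then in $\A_S$ we have
\begin{equation}\label{main}
\dim_\Q(\Q+\Q\mathbf b_k+\cdots+\Q\mathbf b_K)\ge\frac{K-k}{51}\left(\frac{\delta^2}{KL^2}\right)^{1/3}.
\end{equation}
The same inequality holds with $\mathbf e_s$ in place of $\mathbf b_s$.
\end{theorem}

\begin{corollary}\label{C1}
Let $K$ be sufficiently large.

{\rm(i)} At least $\frac1{60}(K/\log K)^{2/3}$ of the elements $Z_\A(s)$ with $s\le K$ are, together with $1$, linearly independent over $\Q$. In particular, the finite double zeta values span a space of infinite dimension.

{\rm(ii)} For at least $\frac1{60}(K/\log K)^{2/3}$ odd integers $s\in[3,K]$, the primes $p$ with $p\nmid B_{p-s}$ have positive upper density.
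\end{corollary}

Theorem \ref{T1} allows different indices $s$ to be served by different primes. The next theorem gives many nonzero residues modulo one and the same prime.

\begin{theorem}\label{T2}
Let $K\ge3$. The primes $p$ for which fewer than $\sqrt K/20$ of the numbers $B_{p-2},\ldots,B_{p-K}$ are nonzero modulo $p$ have upper density $O(K^{-1/2}\log K)$, with an absolute implied constant. The same holds for $E_{p-2},\ldots,E_{p-K}$.
\end{theorem}

\begin{remark}
By Herbrand's theorem, if $s$ is odd and $p\nmid B_{p-s}$, then the $\omega^s$-component of the $p$-class group of the $p$th cyclotomic field is trivial, where $\omega$ is the Teichm\"uller character. So Theorem \ref{T2} provides, for most $p$, many trivial odd components of small index.
\end{remark}

The interval in Theorem \ref{T1} must be longer than $K^{2/3}$. If we ask only for one irrational value, then much shorter intervals suffice.

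\begin{theorem}\label{T3}
Let $1/2<\theta\le1$ and $\varepsilon>0$. For any integer $k\ge2$ and any rational numbers $r_s$, the primes $p$ such that
$$B_{p-s}\equiv r_s\pmod p\quad\text{for all integers } s\in[k,k+k^\theta]$$
have upper density $O(k^{1-2\theta+\varepsilon})$, where the implied constant depends only on $\theta$ and $\varepsilon$. Hence for every large $k$ there is an odd $s\in[k,k+k^\theta]$ with $Z_\A(s)\notin\Q$. The same statements hold for $E_{p-s}$ and $\mathbf e_s$.
\end{theorem}

Our proofs do not single out any particular $s$ with $\mathbf b_s\ne0$. The expected truth is the following statement, which we are unable to prove.

\begin{conjecture}
If $S$ has positive upper density, then $1,\mathbf b_3,\mathbf b_5,\ldots,\mathbf e_3,\mathbf e_5,\ldots$ are linearly independent over $\Q$ in $\A_S$.
\end{conjecture}

Section 2 contains the proofs of Theorem \ref{T1} and Corollary \ref{C1}, and Sections 3 and 4 those of Theorems \ref{T2} and \ref{T3}. Each time we build an integer matrix whose rank is large over $\Q$ and small modulo many primes. This principle is due to Matsusaka \cite{M}; see also \cite{B}. The use of a whole family of derivatives, and of Taylor coefficients with small common denominators, is modelled on Fischler's paper \cite{F2}. Dilations of the variable were used to eliminate real zeta values by Zudilin \cite{Z}, Sprang \cite{Sp}, and Fischler, Sprang and Zudilin \cite{FSZ}. Here we combine derivatives with dilations and eliminate all unknown residues inside one determinant. Only about $\sqrt d$ dilations are then needed for $d$ unknowns, and this is the source of the exponent $2/3$. Section 4 also uses products of solutions, in the spirit of Siegel's method.

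\section{Proof of Theorem \ref{T1}}

We take $\alpha=0$ for Bernoulli numbers and $\alpha=1/2$ for Euler numbers. Let $E_n(x)$ be the Euler polynomials, and set
$$y(t)=\frac{2e^{\alpha t}}{e^t+1}=\sum_{n=0}^\infty E_n(\alpha)\frac{t^n}{n!}.$$
As $E_n(x)\in\Z[1/2][x]$ and $E_n(x)+E_n(x+1)=2x^n$, for any odd prime $p$ we have
\begin{equation}\label{euler}
\sum_{x=0}^{p-1}(-1)^x(x+\alpha)^n=\frac{E_n(\alpha)+E_n(\alpha+p)}2\equiv E_n(\alpha)\pmod p .
\end{equation}
Put $\beta_n=E_{p-1-n}(\alpha)\bmod p$ for $0\le n<p$. If $1\le n\le p-2$, the classical values of $E_{p-1-n}(0)$ and $E_{p-1-n}(1/2)$ give
\begin{equation}\label{beta}
\beta_n=\frac{2(2^{1-n}-1)}nB_{p-n}\quad(\alpha=0),\qquad \beta_n=2^nE_{p-1-n}\quad(\alpha=1/2).
\end{equation}

For a sequence $c=(c_*;c_0,c_1,\ldots)$ and integers $a,j\ge0$, define power series $\psi_{a,j}(t)=\psi_{a,j}(t;c)$ by
\begin{equation}\label{psi}
\psi_{a,j}(0)=\binom{a+j}jc_{a+j},\qquad \psi_{0,j}'=c_*\frac{(-t)^j}{j!}y'(t),\qquad \psi_{a,j}'=\psi_{a-1,j}\ \ (a\ge1).
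\end{equation}
Thus $\psi_{a,j}$ is linear in $c$ and involves only $c_*,c_j,\ldots,c_{a+j}$. The definition makes sense over $\Q$, and also in $\F_p[t]/(t^I)$ when $p>\max\{I,j,2\}$. In the latter ring we write $\beta=(1;\beta_0,\beta_1,\ldots)$.

For rational $c$, the function $\psi_{a,j}$ differs by a polynomial from
$$c_*\int_0^t\frac{(t-u)^a}{a!}\,\frac{(-u)^j}{j!}\,y'(u)\,du .$$
The poles of $y'$ are the points $n\pi\ii$ with $n$ odd, and the polar parts are $2e^{\alpha n\pi\ii}(u-n\pi\ii)^{-2}$. So continuation around $n\pi\ii$ adds to $\psi_{a,j}$ the polynomial
\begin{equation}\label{mono}
c_*\kappa_n\,\frac{\partial}{\partial u}\left(\frac{(t-u)^a}{a!}\,\frac{(-u)^j}{j!}\right)\bigg|_{u=n\pi\ii},\qquad\text{where }\kappa_n=4\pi\ii\, e^{\alpha n\pi\ii}.
\end{equation}

Below, $[\lambda^j]$ denotes the coefficient of $\lambda^j$, and $H_n=\sum_{r=1}^n1/r$.

\begin{lemma}\label{Lcong}
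Let $p>\max\{I,a+j+2\}$ be a prime. In $\F_p[t]/(t^I)$ we have
$$\psi_{a,j}(t;\beta)=[\lambda^j]\sum_{x=0}^{p-1}(-1)^xe^{(x+\alpha-\lambda)t}(x+\alpha-\lambda)^{p-1-a}.$$
\end{lemma}

\begin{proof}
We check \eqref{psi} for the right-hand side. By \eqref{euler}, its value at $t=0$ is $(-1)^j\binom{p-1-a}j\beta_{a+j}=\binom{a+j}j\beta_{a+j}$. Differentiation in $t$ lowers $a$ by one. When $a=0$ it produces the factor $(x+\alpha-\lambda)^p=x+\alpha-\lambda^p$, and so the derivative is $[\lambda^j]e^{-\lambda t}y'(t)$ by \eqref{euler}.
\end{proof}

We shall expand all functions in the variable $v$ given by $e^{-t}=1+4v$. Note that $\F_p[t]/(t^I)=\F_p[v]/(v^I)$ for odd primes $p>I$.

\begin{lemma}\label{Lsize}
Fix $m,n\ge1$, and let $f$ be a fixed product of $m$ functions, each of the form $e^{-\alpha t}\psi_{a,j}(t;c)$ with $c$ rational and $a+j<n$, or of the form $t^j/j!$ with $j\le n$. Set
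$$\Delta_I=\prod_{r=1}^n\lcm(1,\ldots,\lfloor I/r\rfloor).$$
There is a positive integer $C$, independent of $I$, such that the numbers
$$C\Delta_I^m\,[v^i]\bigl(e^{-\nu t}f\bigr)\qquad(0\le i<I,\ \ \nu=0,1,\ldots,2I)$$
are integers of absolute value at most $\exp((mH_n+3)I)$ for all large $I$.
\end{lemma}

\begin{proof}
Let $\mathcal I_n$ consist of the series $\sum_i\gamma_iv^i$ in which each $\gamma_i$ is an integer combination of fractions $1/(n_1\cdots n_r)$ with $0\le r\le n$ and $0<n_1<\cdots<n_r\le i$. It is a $\Z[[v]]$-module, and integration in $v$ sends $\mathcal I_n$ into $\mathcal I_{n+1}$. The series
$$\frac{dt}{dv}=\frac{-4}{1+4v},\qquad e^{-\alpha t}=(1+4v)^\alpha,\qquad y=\frac{(1+4v)^{1-\alpha}}{1+2v}$$
lie in $\Z[[v]]$. Hence $t^j/j!\in\mathcal I_j$, and $e^{-\alpha t}\psi_{a,j}\in\mathcal I_{a+j+1}$ if $c$ is integral. For $i<I$, the exponent of a prime $\ell$ in $n_1\cdots n_r$ is at most $\sum_{e\ge1}\min\{n,\lfloor I/\ell^e\rfloor\}$, which is its exponent in $\Delta_I$. This proves the integrality.

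The prime number theorem gives $\log\Delta_I=(H_n+o(1))I$. Since $f$ is holomorphic for $|v|<1/4$, Cauchy's estimate on $|v|=1/8$ bounds the coefficients by $O(8^I(3/2)^{2I})=O(18^I)$. Finally, $\log18<3$.
\end{proof}

\begin{lemma}\label{Ldet}
Let $M=(M'\,|\,M'')$ be an integer matrix whose entries have absolute value at most $\Omega$. Let $r\ge1$, put $\rho=r+\rank M''$, and assume that $\rank M\ge\rho$. Let $\mathcal P$ be a set of primes such that, for each $p\in\mathcal P$, the columns of $M'$ span over $\F_p$ a space of dimension at most $r/2$ modulo the columns of $M''$. Then
$$\sum_{p\in\mathcal P}\log p\le\frac{2\rho}r\log(\rho\Omega).$$
\end{lemma}

\begin{proof}
Choose a nonzero minor of order $\rho$ which uses $r$ columns of $M'$ and $\rho-r$ columns of $M''$. Its absolute value is at most $(\rho\Omega)^\rho$. Let $\Lambda$ be the lattice of all integer vectors in the rational span of the columns of $M''$. If we replace the chosen columns of $M''$ by a basis of $\Lambda$, the minor is replaced by one of its divisors. As $\Lambda$ contains every column of $M''$, the new square matrix has rank at most $\rho-r/2$ modulo each $p\in\mathcal P$. Its determinant is therefore divisible by $p^{\lceil r/2\rceil}$.
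\end{proof}

\begin{lemma}\label{Lzero}
Let $Y_1,\ldots,Y_\mu$ be tuples, of a common length, of functions holomorphic near $z_0$. Suppose that $dY_i/dz=\sum_jA_{ij}Y_j$ with $A_{ij}\in\C(z)$ regular at $z_0$. For $P\in\C[z]^\mu$ write $R(P)=\sum_iP_iY_i$. There is a constant $C$ with the following property.

Given $D,I\ge1$, let $V$ be the space of those $P$ of degree less than $D$ for which all coordinates of $R(P)$ vanish to order at least $I$ at $z_0$. If for some $P\in V$ the tuple $R(P)$ has $r$ linearly independent coordinates, then
$$\mu D-\dim V\ge rI-C.$$
\end{lemma}

\begin{remark}
This is a form of Shidlovsky's lemma; compare \cite{BB} and \cite{F1}. We give a proof because we need the bound for $\dim V$.
\end{remark}

\begin{proof}
Let $g$ be a common denominator of the $A_{ij}$ with $g(z_0)\ne0$, and put $\nabla P=g(P'+PA)$. Then $R(\nabla P)=gR(P)'$, and $\nabla$ raises degrees by at most a constant $C_1\ge0$. Let $\mathcal M$ be the $\C(z)$-span of the vectors $\nabla^sP$ with $P\in V$ and $s\ge0$. Those with $s<\mu$ already span it, because the spans for $s\le0,1,2,\ldots$ stop growing as soon as two consecutive ones agree. Set
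$$\Lambda=\mathcal M\cap\C[z]^\mu,\qquad\Lambda_I=\{P\in\Lambda:\ R(P)=O((z-z_0)^I)\}.$$
These are free $\C[z]$-modules of the same rank $\mu'\le\mu$.

Take $P\in V$ and $r$ linearly independent coordinates of $R(P)$. The vectors formed by their successive derivatives at $z_0$ span $\C^r$. Hence so do the values at $z_0$ of the same coordinates of $R(\nabla^sP)$, $s\ge0$. By Nakayama's lemma, these coordinates define a surjection $\Lambda\to(\C[z]/(z-z_0)^I)^r$. Thus $\dim_\C\Lambda/\Lambda_I\ge rI$.

Choose a basis $P^{(1)},\ldots,P^{(\mu')}$ of $\Lambda_I$ whose degrees $d_i$ have the least possible sum. The leading coefficient vectors are then linearly independent, so that
\begin{equation}\label{deg}
\deg\sum_if_iP^{(i)}=\max_i(\deg f_i+d_i)\quad\text{for all }f_i\in\C[z].
\end{equation}
Every maximal minor of this basis is divisible by the determinant of the inclusion $\Lambda_I\subseteq\Lambda$, a polynomial of degree $\dim_\C\Lambda/\Lambda_I$. Therefore $\sum_id_i\ge rI$.

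The vectors $(z-z_0)^\mu\nabla^sP$ with $P\in V$ and $s<\mu$ belong to $\Lambda_I$, span $\mathcal M$, and have degree less than $D+C_2$, where $C_2=\mu(1+C_1)$. By \eqref{deg}, every $d_i$ is less than $D+C_2$. Since $V\subseteq\Lambda_I$, we conclude that
$$\dim V\le\sum_i(D+C_2-d_i)\le\mu D+\mu C_2-rI.\qedhere$$
\end{proof}

We now construct the matrix. Fix positive integers $k,h,Q$ and an integer $T\ge0$. Put $N=k+h$ and $z=-e^{-\tau}$. We consider tuples of functions of $\tau$ whose coordinates are indexed by the $Qh$ pairs
$$(q,j),\qquad q=1,3,\ldots,2Q-1,\quad k\le j<N.$$
With $\epsilon_q=(-1)^{(q-1)\alpha}$, let
$$X_a(c)=\bigl(\epsilon_qq^ae^{-\alpha\tau}\psi_{a,j}(\tau/q;c)\bigr)_{q,j}\qquad(0\le a\le T).$$
For each $q$ and for $0\le\nu<q$, $0\le b<N$, let $W_{q,\nu,b}$ be the tuple whose $(q,j)$-coordinate is
$$e^{-\nu\tau/q}\,[\lambda^j]\bigl(\lambda^be^{-\lambda\tau/q}\bigr),$$
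and whose $(q',j)$-coordinates vanish for $q'\ne q$. There are $NQ^2$ of these tuples, and we denote any of them by $W$.

The \emph{column} of a tuple is obtained by substituting $\tau=qt$ in the $(q,j)$-coordinate and listing the coefficients of $1,v,\ldots,v^{I-1}$, for all $(q,j)$. We use the columns of $z^lX_a(c)$ and $z^lW$ with $0\le l<D$. Only $D$ and $I$ will tend to infinity. Observe that the $(q,j)$-coordinate of $z^lX_a(c)$ equals
\begin{equation}\label{coord}
(-1)^nq^ae^{-(n+\alpha)t}\psi_{a,j}(t;c),\qquad\text{where } n=ql+(q-1)\alpha\in\Z\cap[0,qD).
\end{equation}

\begin{lemma}\label{Lmodp}
Let $p>\max\{I,N+T+1,2Q\}$ be a prime. Over $\F_p$, the columns of the tuples $z^lX_a(\beta)$ span a space of dimension at most $p$ modulo the columns of the tuples $z^lW$.
\end{lemma}

\begin{proof}
For $\varphi\in\F_p[x]$ of degree less than $p$, let $\Theta(\varphi)$ be the tuple with coordinates
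$$[\lambda^j]\sum_{x=0}^{p-1}(-1)^xe^{(x-\lambda)t}\varphi\Bigl(\frac{x-\lambda}q\Bigr)\in\F_p[t]/(t^I).$$
The image of the linear map $\Theta$ has dimension at most $p$.

Take $\varphi(x)=(x+l+\alpha)^{p-1-a}$, fix $q$, and let $n$ be as in \eqref{coord}. The summand is $(-1)^xF(x+n)$, where
$$F(x)=q^ae^{(x-n-\lambda)t}(x+\alpha-\lambda)^{p-1-a}.$$
Since $F$ has the odd period $p$,
$$\sum_{x=0}^{p-1}(-1)^xF(x+n)=(-1)^n\sum_{x=0}^{p-1}(-1)^xF(x)-2(-1)^n\sum_{x=0}^{n-1}(-1)^xF(x).$$
By Lemma \ref{Lcong} and \eqref{coord}, the first term gives the coordinates of $z^lX_a(\beta)$. Modulo $\lambda^N$, the second term is an $\F_p$-linear combination of the series $e^{-\nu t}\lambda^be^{-\lambda t}$ with $0<\nu<qD$ and $b<N$. Hence $z^lX_a(\beta)-\Theta(\varphi)$ is a combination of the tuples $z^{l'}W$ with $l'<D$.
\end{proof}

\begin{lemma}\label{LQ}
Let $c^{(1)},\ldots,c^{(d)}$ be rational sequences with $c^{(1)}_*=1$ and $c^{(i)}_*=0$ for $i\ge2$. Put $\mu=d(T+1)+NQ^2$. There is a constant $C$ such that, whenever $QhI>\mu D+C$, the $(T+1)D$ columns of the tuples $z^lX_a(c^{(1)})$ are linearly independent modulo the columns of the tuples $z^lX_a(c^{(i)})$ $(i\ge2)$ and $z^lW$.
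\end{lemma}

\begin{proof}
We first show that Lemma \ref{Lzero} applies to the $\mu$ tuples $X_a(c^{(i)})$ and $W$, with $z_0=-1$. We have $d/d\tau=-z\,d/dz$ and
$$\frac{dX_a}{d\tau}=X_{a-1}-\alpha X_a\quad(a\ge1),\qquad
\frac{dW_{q,\nu,b}}{d\tau}=-\frac{\nu W_{q,\nu,b}+W_{q,\nu,b+1}}q,$$
where $W_{q,\nu,N}=0$. The $(q,j)$-coordinate of $dX_0/d\tau+\alpha X_0$ is $c_*\epsilon_qq^{-1}e^{-\alpha qt}y'(t)(-t)^j/j!$, with $t=\tau/q$. Here $e^{-\alpha qt}y'(t)$ is a polynomial in $e^{-t}$ divided by $(1+e^{-t})^2$, and $1+e^{-t}$ divides $1+e^{-qt}=1-z$. So this tuple is a combination of the $W_{q,\nu,0}$ with coefficients in $(1-z)^{-2}\Q[z]$, as required.

Suppose that the conclusion fails. Then some combination $R$ of our tuples, with polynomial coefficients of degree less than $D$, vanishes to order $I$ at $z=-1$, while the coefficients $P_a(z)$ of the $X_a(c^{(1)})$ are not all zero. We claim that the $Qh$ coordinates of $R$ are linearly independent. Lemma \ref{Lzero} then gives $QhI\le\mu D+C$, which proves the lemma.

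Let $\sum_{q,j}w_{q,j}R_{q,j}=0$. For odd $n>0$ put
$$w_q(u)=\sum_jw_{q,j}\frac{(-u/q)^j}{j!},\qquad\omega_n(u)=\sum_{q\mid n,\ q<2Q}\epsilon_q\,q\,\kappa_{n/q}\,w_q(u).$$
The tuples $W$ and $X_a(c^{(i)})$ with $i\ge2$ are entire in $\tau$. Continuing the relation around $\tau=n\pi\ii$ and using \eqref{mono}, we get
$$\sum_aP_a(z)\,\frac\partial{\partial u}\left(\frac{(\tau-u)^a}{a!}\,\omega_n(u)\right)\bigg|_{u=n\pi\ii}=0.$$
The functions $\tau$ and $z$ are algebraically independent. If $a$ is the largest index with $P_a\ne0$, the coefficient of $\tau^a$ shows that $\omega_n'(n\pi\ii)=0$. The polynomial $\omega_n$ depends periodically on $n$, so $\omega_n'$ has infinitely many zeros. Also $\omega_n(0)=0$ because $k\ge1$. Thus $\omega_n=0$. Taking $n=1,3,\ldots,2Q-1$ in turn, we find that every $w_q$ vanishes. This proves the claim.
\end{proof}

We shall use the density of $S$ in the following form. If $S$ has upper density $\delta$ and $\gamma>0$ is fixed, then by the prime number theorem there is a sequence of integers $D\to\infty$ along which
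\begin{equation}\label{PNT}
\sum_{p\in S,\ I<p\le\gamma D}\log p\ge\delta\gamma D-I-o(D),
\end{equation}
provided that $I=O(D)$.

\begin{proof}[Proof of Theorem \ref{T1}]
Take $T=\lfloor(K-1-k)/2\rfloor$ and $h=T+1$, so that $h\ge(K-k)/2$ and $N\le K$. The tuples $X_a(\beta)$ involve only those $\beta_n$ with $k\le n<K$. Let $d$ be the dimension of the $\Q$-span of $1$ and these $\beta_n$ in $\A_S$. By \eqref{beta}, it is enough to bound $d$ from below.

Choose a basis $\xi_1=1,\xi_2,\ldots,\xi_d$ of this span, and write $\beta_n=\sum_ic_n^{(i)}\xi_i$ with $c_n^{(i)}\in\Q$. Set $c_*^{(1)}=1$, and let all other terms of the sequences $c^{(i)}$ be zero. For every large $p\in S$ we then have
\begin{equation}\label{lin}
X_a(\beta)=X_a(c^{(1)})+\sum_{i=2}^d\xi_i(p)X_a(c^{(i)})
\end{equation}
over $\F_p$, where $\xi_i(p)$ is the $p$-component of $\xi_i$.

Put $Q=\lceil\sqrt{dh/N}\,\rceil$, so that $hQ^2\le\mu=dh+NQ^2\le2NQ^2$. Let $I$ be the least integer allowed by Lemma \ref{LQ}, with $C\ge0$. Then
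$$I=\frac{\mu D}{Qh}+O(1)\quad\text{and}\quad I\ge QD.$$
Let $M'$ consist of the columns of the $z^lX_a(c^{(1)})$, and let $M''$ consist of the other columns in Lemma \ref{LQ}. By \eqref{coord} and Lemma \ref{Lsize} (with $m=1$ and $n=K$), a common factor turns all entries into integers of absolute value at most $\exp((H_K+3)I)$. For large $D$ this factor has no prime divisor greater than $I$.

By Lemmas \ref{Lmodp} and \ref{LQ} and by \eqref{lin}, we may apply Lemma \ref{Ldet} with $r=hD$, $\rho\le\mu D$ and $\mathcal P=S\cap(I,hD/2]$. Together with \eqref{PNT}, this yields
$$\frac{\delta hD}2\le I+\frac{2\mu}h(H_K+3)I+o(D)\le\frac{2\mu L}hI+o(D).$$
Letting $D\to\infty$, we obtain
\begin{equation}\label{key}
\delta h^3\le\frac{4L\mu^2}Q\le16LN^2Q^3.
\end{equation}
Our hypothesis gives $\delta h^3>16LN^2$. Hence $Q\ge2$, and so $Q<2\sqrt{dh/N}$. Now \eqref{key} implies that $\delta h^3\le128LK^{1/2}(dh)^{3/2}$, that is,
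$$d\ge\frac h{128^{2/3}}\left(\frac{\delta^2}{KL^2}\right)^{1/3}.$$
Since $2\cdot128^{2/3}<51$, this proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
For $k=2$ and $\delta=1$, the right-hand side of \eqref{main} is asymptotic to $\frac1{51}(K/\log K)^{2/3}$. Taking all primes for $S$ and recalling \eqref{double}, we get (i).

For (ii), consider the sets $\{p:\ p\nmid B_{p-s}\}$ with $2\le s\le K$. Remove from the primes those of these sets which have density zero, and call the rest $S$. Then $\delta=1$, and the corresponding elements $\mathbf b_s$ vanish in $\A_S$. So the number of the remaining indices $s$ is at least the dimension in \eqref{main} minus one.
\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section we use the tuples of Section 2 with $k=h=1$. Let $c=(1;0,0,\ldots)$. The point of the next lemma is that it does not matter which of the $\beta_n$ are nonzero, so one matrix serves for all the primes in question.

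\begin{lemma}\label{Lsparse}
Let $p$ be as in Lemma \ref{Lmodp}, and suppose that at most $u$ of $\beta_1,\ldots,\beta_{T+1}$ are nonzero. Then over $\F_p$ the columns of the tuples $z^lX_a(c)$ span a space of dimension at most $p+uI$ modulo the columns of the tuples $z^lW$.
\end{lemma}

\begin{proof}
By \eqref{psi},
$$\psi_{a,1}(t;\beta)-\psi_{a,1}(t;c)=\sum_{n=1}^{a+1}n\beta_n\frac{t^{a+1-n}}{(a+1-n)!}.$$
It follows that
$$z^lX_a(\beta)-z^lX_a(c)=\sum_{n=1}^{a+1}n\beta_n\,\frac{z^le^{-\alpha\tau}\tau^{a+1-n}}{(a+1-n)!}\,\bigl(\epsilon_qq^{n-1}\bigr)_q .$$
Whatever $a$ and $l$ are, the $n$th term is the constant vector $(\epsilon_qq^{n-1})_q$ multiplied by an element of $\F_p[\tau]/(\tau^I)$. Thus all these differences lie in a space of dimension at most $uI$. It remains to apply Lemma \ref{Lmodp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $K\ge1400$. Let $S$ be the set of primes in the theorem, and let $\delta$ be its upper density. Take $T=K-2$ and $Q=\lfloor\sqrt K\rfloor$. Apply Lemma \ref{LQ} with $d=1$ and $c^{(1)}=c$, and let $I$ be the least integer that it allows. Then $\mu=K-1+2Q^2\le3K$, and for large $D$ we have
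$$QD\le I\le3.2\sqrt K\,D .$$

Set $r=(K-1)D$. By \eqref{beta}, for $p\in S$ we may take $u=\sqrt K/20+1$ in Lemma \ref{Lsparse}, the extra term accounting for $\beta_1$. As $K\ge1400$,
$$uI\le(0.16K+3.2\sqrt K)D\le r/4 .$$
Let $M'$ and $M''$ consist of the columns of the $z^lX_a(c)$ and of the $z^lW$ respectively, with denominators cleared by Lemma \ref{Lsize}. Lemma \ref{Ldet} applies with $\mathcal P=S\cap(I,r/4]$ and $2\rho/r\le6K/(K-1)\le7$. Using \eqref{PNT} and letting $D\to\infty$, we find that
$$\frac{\delta(K-1)}4\le3.2\sqrt K\,\bigl(1+7(H_K+3)\bigr).$$
Hence $\delta=O(K^{-1/2}\log K)$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Now we take $Q=1$, so that $\tau=t$, and we fix a rational sequence $c$ with $c_*=1$. The tuples of Section 2 become
$$X_a=\bigl(e^{-\alpha t}\psi_{a,j}(t;c)\bigr)_{k\le j<N}\quad(0\le a\le T),\qquad
W_b=\bigl([\lambda^j]\lambda^be^{-\lambda t}\bigr)_{k\le j<N}\quad(0\le b<N).$$
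Let $2\le m\le h$. We form all tensor products $Y_1\otimes\cdots\otimes Y_m$ in which each $Y_i$ is some $X_a$ or $W_b$. Their coordinates are indexed by the integer vectors $\mathbf j\in[k,N)^m$. Let $M$ be the matrix whose columns are those of the tuples $z^lY_1\otimes\cdots\otimes Y_m$ with $0\le l<D$.

\begin{lemma}\label{LtQ}
For some constant $C$ independent of $D$ and $I$, we have
$$\rank M\ge\min\left\{(T+1)^mD,\ \binom hmI-C\right\}.$$
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{LQ} and the Leibniz rule, Lemma \ref{Lzero} applies to the tensor products. The space $V$ of that lemma is the kernel of $M$. For $P\in V$, let $P_{\mathbf a}$ be the coefficient of $X_{a_1}\otimes\cdots\otimes X_{a_m}$. If all $P_{\mathbf a}$ vanish for every $P\in V$, then $\rank M\ge(T+1)^mD$. Otherwise, fix $P\in V$ with some $P_{\mathbf a}\ne0$. It suffices to show that the coordinates of $R=R(P)$ span a space of dimension at least $\binom hm$.

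Fix a value of $t$ near $0$ for which the polynomial
$$\Gamma(u_1,\ldots,u_m)=\sum_{\mathbf a}P_{\mathbf a}(z)\prod_{i=1}^m\frac{(t-u_i)^{a_i}}{a_i!}$$
is nonzero. Identify a vector $(w_{\mathbf j})$ with the polynomial $w=\sum_{\mathbf j}w_{\mathbf j}\prod_i(-u_i)^{j_i}/j_i!$. Write $\Sym$ for the sum over all permutations of $u_1,\ldots,u_m$.

Suppose that $\sum_{\mathbf j}w_{\mathbf j}R_{\mathbf j}=0$ identically. For odd $n$, let $\partial_n$ be continuation around $n\pi\ii$ minus the identity. By \eqref{mono}, continuation translates each $\psi_{a,j}$ by a polynomial. Hence $\partial_{n_1}\cdots\partial_{n_m}$ kills every term with fewer than $m$ factors $\psi_{a,j}$, and sends a product $\psi_1\cdots\psi_m$ of $m$ such factors to $\sum_{\sigma\in S_m}\prod_i\partial_{n_{\sigma(i)}}\psi_i$. Applying this operator to the relation, we see that
$$\frac{\partial^m}{\partial u_1\cdots\partial u_m}\Sym(w\Gamma)$$
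vanishes at all points $(n_1\pi\ii,\ldots,n_m\pi\ii)$ with odd $n_i$. So it is the zero polynomial. Since $\Sym(w\Gamma)$ is divisible by $u_1\cdots u_m$, we get $\Sym(w\Gamma)=0$. Thus the dimension that we seek is at least the rank of the map $w\mapsto\Sym(w\Gamma)$.

The monomials of degree less than $m$ in each variable span $\C(u_1,\ldots,u_m)$ over the field of symmetric functions, and $\Sym$ is the trace of this separable extension. So one such monomial $w_0$ satisfies $\Sym(w_0\Gamma)\ne0$. Our map is then injective on the polynomials $(u_1\cdots u_m)^kw_0f$, where $f$ is symmetric and has degree at most $h-m$ in each variable. These have all their exponents in $[k,N)$, and they form a space of dimension $\binom hm$.
\end{proof}

\begin{lemma}\label{Ltp}
Let $p>\max\{I,mN+T\}$ be a prime such that $c_n\equiv\beta_n\pmod p$ for $k\le n<N+T$. Then the rank of $M$ over $\F_p$ is at most
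$$mNh^mD+m^4Nh^{m-2}p .$$
\end{lemma}

\begin{proof}
Let $Z$ be an indeterminate. We attach to $X_a$ and $W_b$ the polynomials
$$\Phi_a(Z,\lambda)=\sum_{x=0}^{p-1}Z^x(x+\alpha-\lambda)^{p-1-a}\qquad\text{and}\qquad\lambda^b\,\frac{1-Z^p}2$$
over $\F_p$, respectively. In $\F_p[t]/(t^I)$ we have $(-e^t)^p=-1$. So, by Lemma \ref{Lcong}, the tuple attached to such a polynomial $F$ has coordinates $[\lambda^j]e^{-\lambda t}F(-e^t,\lambda)$.

Modulo $1-Z^p$, multiplying $\sum_{x=0}^{p-1}Z^x\varphi(x+\alpha-\lambda)$ by $Z$ amounts to replacing the polynomial $\varphi(x)$ by $\varphi(x-1)$. The successive differences of $x^{p-1}$ span all polynomials of degree less than $p$ over $\F_p$. Therefore each of our polynomials $F$ can be written as
\begin{equation}\label{rankone}
F=A_F(Z)\Phi_0(Z,\lambda)+(1-Z^p)\eta_F(Z,\lambda)
\end{equation}
with polynomials $A_F$ and $\eta_F$, which we fix.

Consider a combination of the columns of $M$, with coefficients $\gamma=(\gamma_{l,F_1,\ldots,F_m})$ in $\F_p$, and put
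$$U=\sum\gamma_{l,F_1,\ldots,F_m}Z^{-l}\prod_{i=1}^mF_i(Z,\lambda_i),\qquad
U_{\mathbf j}(Z,\sigma)=[\lambda_1^{j_1}\cdots\lambda_m^{j_m}]\Bigl(U\prod_{i=1}^me^{-\lambda_i\sigma}\Bigr).$$
Here $\sigma$ is another indeterminate, and the exponentials are taken modulo $\lambda_i^N$. The $\mathbf j$-coordinate of the combination is $U_{\mathbf j}(-e^t,t)$.

We work in the ring $\mathcal R=\F_p[Z]/((1-Z^p)^m)$, which has dimension $mp$ and in which $Z$ is invertible. Expand the products in $U$ by \eqref{rankone}, and group the terms according to the first index $i$ at which the factor $\Phi_0(Z,\lambda_i)$ is chosen. This gives
$$U=\sum_{i=1}^m\Phi_0(Z,\lambda_i)\,G_i\quad\text{in }\mathcal R[\lambda_1,\ldots,\lambda_m],$$
where $G_i$ is linear in $\gamma$ and does not involve $\lambda_i$. For $\mathbf j'=(j_n)_{n\ne i}\in[k,N)^{m-1}$, let $G_{i,\mathbf j'}(\sigma)\in\mathcal R[\sigma]$ be the coefficient of $\prod_{n\ne i}\lambda_n^{j_n}$ in $G_i\prod_{n\ne i}e^{-\lambda_n\sigma}$. Its degree is less than $mN<p$. If no entry of $\mathbf j'$ equals $k$, then its derivative is minus the sum of the $G_{i,\mathbf j''}$, where $\mathbf j''$ runs over the vectors obtained by lowering one entry of $\mathbf j'$ by one.

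By induction on the sum of the entries, all $G_{i,\mathbf j'}$ therefore vanish provided that
\begin{itemize}
\item[(a)] $G_{i,\mathbf j'}(0)=0$ for all $i$ and $\mathbf j'$;
\item[(b)] $G_{i,\mathbf j'}(\sigma)=0$ whenever some entry of $\mathbf j'$ equals $k$.
\end{itemize}
The number of linear conditions on $\gamma$ in (a) and (b) is at most
$$m\cdot mp\,\bigl(h^{m-1}+(m-1)h^{m-2}\cdot mN\bigr)\le m^4Nh^{m-2}p .$$

If they hold, then every $U_{\mathbf j}$ is divisible by $(1-Z^p)^m$. The exponents of $Z$ in $U_{\mathbf j}$ lie in $(-D,mp]$, so those in the quotient lie in $(-D,0]$. Hence each of the $h^m$ coordinates $U_{\mathbf j}(-e^t,t)$ belongs to the span of the $mND$ series $t^be^{-\nu t}$ with $0\le b<mN$ and $0\le\nu<D$. The bound for the rank follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $m\ge2$ with $2/m<\varepsilon$. We may assume that $k$ is large in terms of $m$ and $\theta$. Put
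$$T=\lfloor k^\theta/2\rfloor,\qquad h=\bigl\lfloor T(8mk)^{-1/m}\bigr\rfloor .$$
Then $h\ge m$, $N+T\le k+k^\theta\le2k$ and $(T+1)^m\ge4mNh^m$. Let $S$ be the set of primes in the theorem, and let $\delta$ be its upper density. By \eqref{beta}, there is a rational sequence $c$ with $c_*=1$ such that $c_n\equiv\beta_n\pmod p$ for $k\le n<N+T$ and all large $p\in S$.

Set
$$I=5m^{m+1}ND,\qquad r=4mNh^mD .$$
Since $\binom hm\ge(h/m)^m$, Lemma \ref{LtQ} gives $\rank M\ge r$ for large $D$. By Lemma \ref{Ltp}, the rank of $M$ over $\F_p$ is at most $r/2$ for all $p\in S$ with $I<p\le h^2D/m^3$. We clear denominators by Lemma \ref{Lsize} with $n=2k$, and apply Lemma \ref{Ldet} with $M''$ empty and $\rho=r$. In view of \eqref{PNT}, letting $D\to\infty$ we obtain
$$\frac{\delta h^2}{m^3}\le5m^{m+1}N\bigl(1+2(mH_{2k}+3)\bigr).$$
As $h\gg_mk^{\theta-1/m}$, this gives
$$\delta\ll_mk^{1-2\theta+2/m}\log k\ll_\varepsilon k^{1-2\theta+\varepsilon}.$$

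Finally, take $\varepsilon<2\theta-1$. Then $\delta<1$ for all large $k$, uniformly in the numbers $r_s$. So the elements $\mathbf b_s$ (or $\mathbf e_s$) of $\A$ with $k\le s\le k+k^\theta$ cannot all be rational.
\end{proof}

\end{document}
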